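\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
{\bf THE MINIMUM NUMBER OF MONOCHROMATIC 3-TERM ARITHMETIC PROGRESSIONS:
A SOLUTION OF GRAHAM'S PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 20pt

\begin{abstract}
Write $V(n)$ for the least number of monochromatic $3$-term arithmetic
progressions that a $2$-coloring of $\{1,2,\dots,n\}$ can have. We prove that
$$V(n)=\frac{117}{2192}n^2-\frac n2+O(1).$$
This solves a problem of Graham and confirms the constant predicted by Parrilo,
Robertson and Saracino. We also prove that every optimal coloring agrees with
their twelve-block coloring, up to exchanging the colors, at all but a bounded
number of integers.
\end{abstract}

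\section*{\normalsize 1. Introduction}

For a coloring $\chi:[n]=\{1,\dots,n\}\to\{-1,1\}$, let $V(\chi)$ count the
monochromatic progressions $a,a+d,a+2d$ with $d\ge1$, and let
$V(n)=\min_\chi V(\chi)$. In 1999 Graham offered \$100 for the following problem
(see [PRS]).

\begin{quote}
Find the constant $\beta$ for which $V(n)=(\beta+o(1))n^2$.
\end{quote}

The analogous constant for Schur triples is $\frac1{22}$ ([RZ], [S], [D]). For
progressions a random coloring gives $\frac1{16}$. Parrilo, Robertson and
Saracino [PRS] showed that one can do better, and obtained
$$\left(\tfrac{1675}{32768}+o(1)\right)n^2\le V(n)\le
\left(\tfrac{117}{2192}+o(1)\right)n^2 .$$
Their coloring, found independently by Butler, Costello and Graham [BCG],
consists of twelve blocks of alternating colors, with lengths proportional to
\begin{equation}\label{blocks}
28,\ 6,\ 28,\ 37,\ 59,\ 116,\ 116,\ 59,\ 37,\ 28,\ 6,\ 28 .
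\end{equation}
The authors of [PRS] expected it to be optimal. Butler, Graham and Lu [BGL]
state this expectation in the following form.

\medskip\noindent
{\bf Conjecture.} $V(n)=\frac{117}{2192}n^2+O(n)$.
\medskip

Greenwood, Kariv and Williams [GKW] proved that (\ref{blocks}) is asymptotically
optimal among the antisymmetric colorings with at most twelve blocks. Other
recent work ([DMPT], [YM]) concerns the patterns for which a random coloring can
be beaten. For unrestricted colorings we know of no published improvement on the
bounds of [PRS].

We prove the conjecture, with a bounded error term and a description of the
nearly optimal colorings. Let $\chi_n$ be the coloring (\ref{blocks}) of $[n]$,
rounded as in Section 2. Let $r(\chi)$ be the smaller of the Hamming distances
from $\chi$ to $\chi_n$ and to $-\chi_n$. We show that there are absolute
constants $c,C>0$ such that every coloring satisfies
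$$V(\chi)\ \ge\ \frac{117}{2192}n^2-\frac n2+c\,r(\chi)^2-C$$
(Theorem \ref{lower}), and that $\chi_n$ attains this bound up to $O(1)$
(Theorem \ref{main}). In particular $\beta=\frac{117}{2192}$.

As in [PRS], we express $V(\chi)$ through a quadratic form, average the coloring
over finitely many intervals, and add a diagonal form in order to reach a
positive semidefinite one. Two further steps make the bound exact. The first is
an unequal partition into $33$ intervals, with estimates for the averaging error
that lose nothing on the coloring (\ref{blocks}). The second is the use of a few
inequalities modeled on the triangle inequalities for the cut polytope [BM]. What
remains is the positive definiteness of two explicit matrices, of orders $17$ and
$15$. Certificates for both are printed in the Appendix.

All implied constants below are absolute.

\section*{\normalsize 2. Preparing the Lower Bound}

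We work on an interval, as in [BCG] and [GKW]. Put $L=548$, the sum of the
numbers in (\ref{blocks}). For a bounded measurable function $f$ on $[0,L]$,
extended by zero to the line, let $F(t)=\int_{-\infty}^tf$ and
\begin{align*}
Q(f)&=\iint_{0\le 2t-s\le L}f(s)f(t)\,ds\,dt+\tfrac14F(L)^2,\\
g_f(t)&=F(2t)-F(2t-L)+F\left(\tfrac{t+L}2\right)-F\left(\tfrac t2\right)+\tfrac12F(L).
\end{align*}
The bilinear form $\int\psi g_f$ is symmetric in $\psi$ and $f$, and
\begin{equation}\label{polar}
Q(f)=\tfrac12\int fg_f,\qquad Q(f+\psi)=Q(f)+\int\psi g_f+Q(\psi).
\end{equation}

Given a coloring $\chi$ of $[n]$, let $f_\chi$ equal $\chi(i)$ on
$((i-1)L/n,\,iL/n]$. Let $\nu(\chi)$ be the number of $i<n$ with
$\chi(i)\ne\chi(i+1)$. The next lemma is the reduction from triples to pairs used
in [S], [D] and [PRS], with a more precise error term.

\begin{lemma}\label{count}
For every coloring $\chi$ of $[n]$,
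$$V(\chi)=\frac{n^2}{16}-\frac n2+\frac{n^2}{4L^2}Q(f_\chi)
+\frac1{16}\Big(\sum_{i=1}^n(-1)^i\chi(i)\Big)^2+O(\nu(\chi)+1).$$
\end{lemma}

\begin{proof}
Assume $n\ge3$. The quantity
$\frac14(1+\chi(a)\chi(b)+\chi(a)\chi(c)+\chi(b)\chi(c))$ is $1$ if $a,b,c$ have
the same color and $0$ otherwise. Sum it over the $\lceil n^2/2\rceil$ solutions
of $a+b=2c$ in $[n]$. This gives
$$4(2V(\chi)+n)=\lceil n^2/2\rceil+m_0^2+m_1^2+2\sum_{k=1}^nS_k,
\qquad S_k=\sum_{\substack{a,c\in[n]\\2c-a=k}}\chi(a)\chi(c),$$
where $m_0$ and $m_1$ are the sums of $\chi$ over the even and the odd integers.

Consider the square $(a-1,a)\times(c-1,c)$ in the $(s,t)$-plane, and put
$k=2c-a$. Its intersection with the strip $0\le2t-s\le n$ has area $1$ if
$2\le k\le n-1$, area $\frac34$ if $k\in\{1,n\}$, area $\frac14$ if
$k\in\{0,n+1\}$, and area $0$ otherwise. Hence
$$\sum_{k=1}^nS_k+\frac{(m_0+m_1)^2}4=\frac{n^2}{L^2}Q(f_\chi)
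+\frac{S_1-S_0+S_n-S_{n+1}}4 .$$
The terms of $S_1$ and $S_0$ with the same $c$ cancel unless
$\chi(2c-1)\ne\chi(2c)$, and at most one term is unmatched. So
$S_1-S_0=O(\nu(\chi)+1)$, and likewise for $S_n-S_{n+1}$. Finally use
$m_0^2+m_1^2=\frac12(m_0+m_1)^2+\frac12(m_0-m_1)^2$.
\end{proof}

Let $f^*:[0,L]\to\{-1,1\}$ be the right-continuous function that starts with the
value $1$ and changes sign at the eleven \emph{breakpoints}
$$28,\ 34,\ 62,\ 99,\ 158,\ 274,\ 390,\ 449,\ 486,\ 514,\ 520.$$
Define $\chi_n(i)=f^*((i-\frac12)L/n)$, and write $g^*=g_{f^*}$.

\begin{lemma}\label{star}
We have $Q(f^*)=-10960=-\frac5{137}L^2$. On $[0,L]$ the function $g^*$ is
continuous and piecewise linear, it vanishes exactly at the breakpoints, and
$f^*g^*\le0$.
\end{lemma}

\begin{proof}
We have $g^*(L-t)=-g^*(t)$. On $[0,274]$ the definition shows that $g^*$ is the
linear interpolation of the following values.
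$$
\begin{array}{c|rrrrrrrrr}
t&0&14&17&31&49.5&56&68&79&124\\
g^*&-44&-16&-22&6&-31&-18&18&40&-50\\ \hline
t&137&195&198&224.5&232&243&257&260&274\\
g^*&-63&111&108&55&70&81&39&42&0
\end{array}
$$
This gives the zeros and the signs, and also $\int_0^{274}|g^*|=10960$. Now apply
(\ref{polar}).
\end{proof}

Since $\frac1{16}-\frac14\cdot\frac5{137}=\frac{117}{2192}$, our main task is to
prove that $Q(f)\ge-10960$ whenever $|f|\le1$.

\section*{\normalsize 3. Proof of the Lower Bound}

Partition $[0,L]$ into $33$ \emph{cells} $I_j=(y_{j-1},y_j)$, of lengths $h_j$.
Here $y_0=0$, $y_{33-j}=L-y_j$, and the $y_j$ are listed in Table \ref{cells}.
The table also defines nonnegative constants $\sigma_j$ and $d_j$, extended by
$\sigma_{34-j}=\sigma_j$ and $d_{34-j}=d_j$. Its last row gives the mean $x_j^*$
of $f^*$ on $I_j$, and $x^*_{34-j}=-x^*_j$.

\begin{table}[ht]
\centering\footnotesize
\setlength{\arraycolsep}{3.5pt}
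\renewcommand{\arraystretch}{1.3}
$\begin{array}{c|*{17}{c}}
j&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16&17\\ \hline
y_j&14&22&28&34&44&56&68&78&88&112&142&174&218&230&252&267&281\\
h_j&14&8&6&6&10&12&12&10&10&24&30&32&44&12&22&15&14\\
\sigma_j&3&3&2&0&2&3&\frac52&3&3&2&3&3&3&3&3&3&3\\
8d_j&28&24&0&0&0&48&0&324&356&0&86&0&941&1023&2316&504&0\\
x_j^*&1&1&1&-1&1&1&0&-1&-1&\frac1{12}&1&0&-1&-1&-1&-1&0
\end{array}$
\caption{The first seventeen cells.}\label{cells}
\end{table}

Fix a measurable $f:[0,L]\to[-1,1]$. Let $x_j$ be its mean on $I_j$, and let
$\bar f$ be the step function with these values. Put
$$\varphi=\tfrac12(f+\bar f),\qquad \bar F(t)=\int_0^t\bar f,\qquad \rho=F-\bar F.$$
Then $|\varphi|\le1$, the mean of $\varphi$ on $I_j$ is also $x_j$, and $\rho$
vanishes at every $y_j$. By (\ref{polar}) and integration by parts,
\begin{equation}\label{error}
Q(f)-Q(\bar f)=\int_0^L(f-\bar f)g_\varphi=-\int_0^L\rho\,g_\varphi' .
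\end{equation}
Almost everywhere $|g'_\varphi|\le3$, and
\begin{equation}\label{slope}
g'_\varphi(t)=2\varphi(2t)+\tfrac12\varphi(274+t/2)-\tfrac12\varphi(t/2)
\qquad(0<t<274).
\end{equation}
We first bound (\ref{error}) in terms of $x=(x_1,\dots,x_{33})$, and then solve
the resulting finite problem.

\subsection*{\normalsize 3.1 The Averaging Error}

Let $(\alpha,\alpha+\ell)$ be a component of $\{\rho\ne0\}$ inside $I_j$. There
$-1-x_j\le\rho'\le1-x_j$. So the graph of $|\rho|$ over this component lies under
a triangle with base $\ell$ whose sides have absolute slopes $1-x_j$ and $1+x_j$.
The height of this triangle is $\ell(1-x_j^2)/2$. Summing the areas over the
components, we obtain
\begin{equation}\label{tent}
\int_{I_j}|\rho|\le\tfrac14h_j^2(1-x_j^2).
\end{equation}
On most cells we combine this with $|g'_\varphi|\le3$. At the breakpoints $28$,
$34$ and $99$, however, $g^*$ has slope only $\pm2$. Near them we shall write
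$|g'_\varphi|\le2+D$ and use the following lemma for the part involving $D$.

\begin{lemma}\label{weight}
Let $J$ be a union of cells, each of length at most $2h$, and let $D:J\to[0,1]$
be measurable. Let $k,k'\ge1$ and $a,b\in[-1,1]$. Suppose that
$$\frac1{|J|}\int_JD\le k\,\frac{1-\omega a}2+k'\,\frac{1-\omega b}2$$
for both $\omega=1$ and $\omega=-1$. Then
$$\int_J|\rho|D\le\frac{h|J|}8\left(2k(1-a^2)+2k'(1-b^2)+(a-b)^2\right).$$
\end{lemma}

\begin{proof}
Let $\theta\in[0,1]$ be the mean of $D$. The triangles described above have
height at most $h$ on $J$. So $|\rho|\le h$ on $J$, and for $0\le\lambda\le h$
the set $\{t\in J:|\rho(t)|>\lambda\}$ has measure at most $|J|(1-\lambda/h)$.
Therefore
$$\int_J|\rho|D\le|J|\int_0^h\min(\theta,1-\lambda/h)\,d\lambda
=\frac{h|J|}2(2\theta-\theta^2).$$
With $u=(1-a)/2$ and $v=(1-b)/2$, it remains to show that
$$2\theta-\theta^2\le K(u,v):=2ku(1-u)+2k'v(1-v)+(u-v)^2 .$$
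Put $w=ku+k'v$. The hypothesis says that $\theta\le\min(w,\,k+k'-w)$. We have
$$K(u,v)-(2w-w^2)=(k-1)^2u^2+(k'-1)^2v^2+2(kk'-1)uv\ge0,$$
which settles the case $w\le1$. The symmetry $K(u,v)=K(1-u,1-v)$ settles the case
$k+k'-w\le1$.

Otherwise $(u,v)$ lies in the polygon cut out of $[0,1]^2$ by
$1\le w\le k+k'-1$. Each vertex of this polygon is $(1,0)$, or $(0,1)$, or lies
on one of the two cutting lines, and so $K\ge1$ at each vertex. Since $k,k'\ge1$,
the function $K$ is concave. Hence $K\ge1\ge2\theta-\theta^2$ on the polygon.
\end{proof}

The shortest block, $I_4=(28,34)$, has to be treated together with its double
$I_7=(56,68)$.

\begin{lemma}\label{short}
We have
$$\left|\,2\int_{I_4}\rho(t)\varphi(2t)\,dt-\frac12\int_{I_7}\rho(t)\varphi(t/2)\,dt\,\right|\le18 .$$
\end{lemma}

\begin{proof}
After a change of variables and an integration by parts, the negative of the
expression inside the bars is
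$$\int_{I_4}\big(\rho(2t)\varphi(t)-2\rho(t)\varphi(2t)\big)\,dt
=\int_{I_4}\big(f(t)F(2t)-\bar f(t)\bar F(2t)\big)\,dt .$$
Let $\mu=\frac12(F(56)+F(68))$. For $t\in I_4$ we have
$F(2t)=\mu+\int_{I_4}\sgn(t-s)f(2s)\,ds$. Also
$\int_{I_4}\bar f(t)\bar F(2t)\,dt=\mu\int_{I_4}f$. So the last display equals
$$\iint_{I_4^2}\sgn(t-s)f(t)f(2s)\,ds\,dt
=2\iint_{I_4^2}\sgn(t-s)p_-(t)p_+(s)\,ds\,dt,$$
where $p_\pm(t)=\frac12(f(t)\pm f(2t))$ and we have used the antisymmetry of the
kernel. Since $|p_+|+|p_-|\le1$, the $L^1(I_4)$ norms of $p_+$ and $p_-$ add up
to at most $6$. Twice their product is thus at most $18$.
\end{proof}

Let $A=(7x_1+4x_2)/11$ and $B=(11x_{13}+3x_{14})/14$. These are the means of $f$,
and of $\varphi$, on $(0,22)$ and on $(174,230)$. Write $x'$ for the reversed
vector, $x'_j=x_{34-j}$. Define quadratic forms on $\mathbb R^{33}$ by
\begin{align*}
P(x)&=55A^2+\tfrac{75}2x_{18}^2-\tfrac{55}4(A-x_{18})^2
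      +84B^2+72x_{20}^2-36(B+x_{20})^2,\\
q(x)&=Q(\bar f)+\sum_{j=1}^{33}\left(\tfrac14\sigma_jh_j^2+d_j\right)x_j^2+P(x)+P(x').
\end{align*}

\begin{lemma}\label{reduce}
$\displaystyle Q(f)+10960\ge q(x)+\sum_{j=1}^{33}d_j(1-x_j^2)$.
\end{lemma}

\begin{proof}
We bound $\int\rho g'_\varphi$ on the cells $I_1,\dots,I_{16}$, using
(\ref{slope}). Note that $|\xi-\eta|\le(1-\omega\xi)+(1-\omega\eta)$ for
$\xi,\eta\in[-1,1]$ and $\omega=\pm1$.

On $J=I_3\cup I_4\cup I_5$, which is $(22,44)$ up to endpoints, put
$D_1(t)=\frac12|\varphi(274+t/2)-\varphi(t/2)|$. Since $I_{18}=(281,296)$,
$$\int_JD_1\le\int_{11}^{22}(1-\omega\varphi)+\int_{285}^{296}(1-\omega\varphi)
\le22(1-\omega A)+15(1-\omega x_{18}).$$
Lemma \ref{weight}, with $h=5$, $k=2$ and $k'=\frac{15}{11}$, gives
\begin{equation}\label{D1}
\int_J|\rho|D_1\le55(1-A^2)+\tfrac{75}2(1-x_{18}^2)+\tfrac{55}4(A-x_{18})^2 .
\end{equation}

On $I_{10}=(88,112)$ put $D_2(t)=\frac12|\varphi(2t)+\varphi(274+t/2)|$. Since
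$I_{20}=(318,330)$,
$$\int_{I_{10}}D_2\le\frac14\int_{176}^{224}(1+\omega\varphi)+\int_{318}^{330}(1-\omega\varphi)
\le14(1+\omega B)+12(1-\omega x_{20}).$$
Lemma \ref{weight}, with $h=12$, $k=\frac76$, $k'=1$ and $a=-B$, gives
\begin{equation}\label{D2}
\int_{I_{10}}|\rho|D_2\le84(1-B^2)+72(1-x_{20}^2)+36(B+x_{20})^2 .
\end{equation}
The right sides of (\ref{D1}) and (\ref{D2}) add up to $\frac{497}2-P(x)$.

Now remove from (\ref{slope}) its first term on $I_4$ and its last term on $I_7$.
By Lemma \ref{short}, the removed terms contribute at most $18$ to
$\int\rho g'_\varphi$. The absolute value of what remains of $g'_\varphi$ is at
most
$$2+D_1\ \text{ on } I_3\cup I_5,\qquad D_1\ \text{ on } I_4,\qquad
\tfrac52\ \text{ on } I_7,\qquad 2+D_2\ \text{ on } I_{10},$$
and at most $3$ elsewhere. On each cell $I_j$ the constant part of this bound is
$\sigma_j$, and to it we apply (\ref{tent}).

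The cells $I_{18},\dots,I_{33}$ are handled by applying the same argument to
$f(L-t)$. On $I_{17}$ we use $|g'_\varphi|\le3$. Then (\ref{error}) yields
$$Q(f)\ge Q(\bar f)-\sum_{j=1}^{33}\tfrac14\sigma_jh_j^2(1-x_j^2)-36-497+P(x)+P(x').$$
From Table \ref{cells}, $\sum_j\frac14\sigma_jh_j^2=9014.5$ and
$\sum_jd_j=1412.5$. The lemma follows because $9014.5+36+497+1412.5=10960$.
\end{proof}

\subsection*{\normalsize 3.2 A Semidefinite Certificate}

Split $x$ into its even and odd parts, $e=\frac12(x+x')$ and $o=\frac12(x-x')$.
As $q(x')=q(x)$, we have $q(x)=q(e)+q(o)$. Put
$$\Delta=Q(f)+10960,\qquad \delta_j=1-e_j^2-o_j^2\ge0 .$$
Lemma \ref{reduce} now reads
\begin{equation}\label{split}
2\Delta\ge2q(e)+2q(o)+4\sum_{j=1}^{16}d_j\delta_j .
\end{equation}

For every $j$ we have $|e_j|+|o_j|\le1$. It follows that, for all $i$ and $j$,
\begin{align}
\delta_j&\ge\pm2e_ie_j-2e_j^2,\label{tri1}\\
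\delta_j&\ge e_i^2-e_j^2-(o_i-o_j)^2.\label{tri2}
\end{align}
Indeed, $\delta_j\ge1-e_j^2-(1-|e_j|)^2=2|e_j|-2e_j^2$, which gives (\ref{tri1}).
The difference between the two sides of (\ref{tri2}) is
$1-2o_io_j+o_i^2-e_i^2\ge(1-|o_i|)^2-e_i^2\ge0$.

We use six of these inequalities, with the following weights.
$$
\begin{array}{c|cccccc}
j&13&14&15&15&16&16\\
i&16&4&12&16&4&17\\
\text{inequality}&(\ref{tri2})&(\ref{tri1}),+&(\ref{tri1}),-&(\ref{tri2})&(\ref{tri1}),+&(\ref{tri1}),+\\
\text{weight}&117&9&198&25&5&56
\end{array}
$$
For each $j$ the total weight is at most $d_j$. So (\ref{split}) implies
\begin{equation}\label{cert}
2\Delta\ge H_+(e)+H_-(o)+4d_8\delta_8,
\end{equation}
where $H_+$ and $H_-$ are the following forms on even and on odd vectors:
\begin{align*}
H_+(e)&=2q(e)+4\big(-117e_{13}^2-18e_{14}^2-421e_{15}^2+20e_{16}^2\\
&\hspace{6.5em}+18e_4e_{14}+10e_4e_{16}-396e_{12}e_{15}+112e_{16}e_{17}\big),\\
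H_-(o)&=2q(o)-4\big(117(o_{16}-o_{13})^2+25(o_{16}-o_{15})^2\big).
\end{align*}

\begin{lemma}\label{psd}
The form $H_+$ is positive definite. The form $H_-$ is positive semidefinite,
and its kernel is spanned by $x^*$.
\end{lemma}

\begin{proof}
We first check that $\nabla q(x^*)=0$; the $d_j$ were chosen for this purpose. By
(\ref{polar}), $\partial Q(\bar f)/\partial x_j=\int_{I_j}g_{\bar f}$. At $x=x^*$
these integrals, for $j=1,\dots,17$, are exactly
\begin{gather*}
-371,\ -142,\ -36,\ 0,\ -100,\ -228,\ 0,\ 231,\ 239,\ -48,\\
-1371.5,\ 0,\ 3271.25,\ 651.75,\ 1305,\ 538.5,\ 0 .
\end{gather*}
The partial derivatives of $P(x)+P(x')$ at $x^*$ are $70,40,-132,-180,-75$ for
$j=1,2,13,14,16$, and zero for the other $j\le17$. Adding these two lists to
$(\frac12\sigma_jh_j^2+2d_j)x_j^*$ gives zero in every case. The indices $j>17$
follow by symmetry.

Since $x^*_{13}=x^*_{15}=x^*_{16}=-1$, we conclude that
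$H_-(o+\lambda x^*)=H_-(o)$ for all $\lambda$. It therefore suffices to prove
that $H_+$ is positive definite, and that $H_-$ is positive definite on the
subspace $o_{13}=0$.

The Appendix gives the matrices $N_+$ and $N_-$ of these two forms in suitable
coordinates. For each of them it also gives an upper triangular matrix $U$ with
positive diagonal, such that
\begin{equation}\label{ldl}
\Big|\,N_{ij}-\tfrac1{100}\mathbf 1_{i=j}-\sum_k\frac{U_{ki}U_{kj}}{U_{kk}}\,\Big|<0.00055
\qquad\text{for all } i,j.
\end{equation}
Thus $N$ is the sum of a positive semidefinite matrix, $\frac1{100}$ times the
identity, and a symmetric matrix of operator norm at most
$17\cdot0.00055<\frac1{100}$. Hence $N$ is positive definite.
\end{proof}

By (\ref{cert}) and Lemma \ref{psd} we have $\Delta\ge0$. This proves the
continuous form of the conjecture.

\begin{theorem}\label{cont}
Every measurable $f:[0,L]\to[-1,1]$ satisfies $Q(f)\ge Q(f^*)=-\frac5{137}L^2$.
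\end{theorem}

\subsection*{\normalsize 3.3 Stability}

Theorem \ref{cont} and Lemma \ref{count} already give
$V(n)\ge\frac{117}{2192}n^2-O(n)$. To find the linear term we must control
$\nu(\chi)$, and the same certificate does this.

\begin{lemma}\label{stable}
$\min\big(\|f-f^*\|_1,\ \|f+f^*\|_1\big)=O(\sqrt\Delta)$.
\end{lemma}

\begin{proof}
Note that $\Delta=O(1)$. By (\ref{cert}) and Lemma \ref{psd}, we have
$e=O(\sqrt\Delta)$ and $o=\lambda x^*+O(\sqrt\Delta)$, where
$\lambda=-o_{13}\in[-1,1]$. We also have $\delta_8=O(\Delta)$. As $x_8^*=-1$, it
follows that $1-\lambda^2=O(\sqrt\Delta)$. Replacing $f$ by $-f$ if necessary, we
get $x=x^*+O(\sqrt\Delta)$.

Call a cell \emph{mixed} if $f^*$ is not constant on it. The mixed cells are
$(56,68)$, $(88,112)$, $(142,174)$, their reflections, and $(267,281)$. Write
$\psi=f-f^*=\psi_0+\psi_1$, where $\psi_1$ is the restriction of $\psi$ to the
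mixed cells. On any other cell $\psi$ has constant sign, so
$\|\psi_0\|_1=O(\sqrt\Delta)$.

The map $t\mapsto2t\bmod L$ sends the mixed cells to $(112,136)$, $(176,224)$,
$(284,348)$, their reflections, and $(534,548)\cup[0,14)$. None of these sets
meets a mixed cell. Hence the indicator of $0\le2t-s\le L$ is constant on the
product of any two mixed cells. So $Q(\psi_1)$ is a quadratic form in the means
of $\psi$ on these cells, and $Q(\psi_1)=O(\Delta)$. Consequently
$$Q(\psi)=O\big(\Delta+\sqrt\Delta\,\|\psi\|_1\big).$$

By Lemma \ref{star}, $\psi g^*=|\psi||g^*|$, and $|g^*(t)|$ is at least a
positive constant times the distance from $t$ to the nearest breakpoint. Since
$|\psi|\le2$, at least half of $\|\psi\|_1$ comes from points at distance at
least $\|\psi\|_1/88$ from all eleven breakpoints. Thus
$\int\psi g^*\ge c_0\|\psi\|_1^2$ for an absolute $c_0>0$. Now (\ref{polar})
gives
$$c_0\|\psi\|_1^2\le\Delta-Q(\psi)=O\big(\Delta+\sqrt\Delta\,\|\psi\|_1\big),$$
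and so $\|\psi\|_1=O(\sqrt\Delta)$.
\end{proof}

Apply this to $f=f_\chi$, and let $r=r(\chi)$. The functions $f_{\chi_n}$ and
$f^*$ differ on at most eleven of the $n$ intervals used to define $f_{\chi_n}$.
Hence $\|f_\chi\pm f^*\|_1\ge2L(r-11)/n$ for both signs. By Lemma \ref{stable}
there is an absolute $c_1>0$ with
$$\frac{n^2}{4L^2}\,\Delta\ge c_1\max(r-11,0)^2 .$$
Moreover $\nu(\chi)\le2r+11$. So Lemma \ref{count} gives
$$V(\chi)\ge\frac{117}{2192}n^2-\frac n2+c_1\max(r-11,0)^2-O(r+1).$$
Absorbing the term that is linear in $r$ into the quadratic one, we obtain the
lower bound.

\begin{theorem}\label{lower}
There are absolute constants $c,C>0$ such that, for every $n$ and every
$2$-coloring $\chi$ of $[n]$,
$$V(\chi)\ge\frac{117}{2192}n^2-\frac n2+c\,r(\chi)^2-C .$$
\end{theorem}

\section*{\normalsize 4. The Matching Upper Bound}

The coloring $\chi_n$ and the leading term of $V(\chi_n)$ are due to [PRS] and
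[BCG]. Lemma \ref{count} supplies the next term.

\begin{theorem}\label{main}
We have
$$V(n)=\frac{117}{2192}n^2-\frac n2+O(1).$$
If $V(\chi)\le V(n)+k$, then $\chi$ differs from $\chi_n$ or from $-\chi_n$ at
$O(\sqrt{k+1})$ integers. In particular, every optimal coloring is within a
bounded Hamming distance of $\chi_n$ or $-\chi_n$.
\end{theorem}

\begin{proof}
The function $\psi=f_{\chi_n}-f^*$ is supported within distance $L/n$ of the
breakpoints, and there $g^*=O(1/n)$ by Lemma \ref{star}. So (\ref{polar}) gives
$Q(f_{\chi_n})=Q(f^*)+O(n^{-2})$. Since $\chi_n$ has at most twelve blocks, both
$\nu(\chi_n)$ and $\sum_i(-1)^i\chi_n(i)$ are bounded. By Lemma \ref{count},
$$V(\chi_n)=\frac{117}{2192}n^2-\frac n2+O(1).$$
All the assertions now follow from Theorem \ref{lower}.
\end{proof}

\section*{\normalsize 5. Questions for Further Study}

We have not tried to estimate the constants in Theorem \ref{lower}. With good
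values one might find $V(n)$ exactly, and decide whether every optimal coloring
has exactly twelve blocks once $n$ is large.

The reduction from triples to pairs is available for every equation in three
variables. It would be interesting to know whether the argument of Section 3 can
prove the optimality of the block colorings proposed in [BCG] for other
three-point patterns.

For progressions of length four or more the count is no longer quadratic in the
coloring, and for lengths four and five colorings built from residues beat the
known block colorings [BGL]. Our method does not apply to these cases.

\section*{\normalsize References}
{\footnotesize
\noindent[BM] F. Barahona and A. R. Mahjoub, On the cut polytope,
{\it Math. Programming} {\bf 36} (1986), 157--173.

\noindent[BCG] S. Butler, K. P. Costello and R. Graham, Finding patterns avoiding
many monochromatic constellations, {\it Experiment. Math.} {\bf 19} (2010), 399--411.

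\noindent[BGL] S. Butler, R. Graham and L. Lu, Unrolling residues to avoid
progressions, arXiv:1209.2687.

\noindent[D] B. Datskovsky, On the number of monochromatic Schur triples,
{\it Adv. in Appl. Math.} {\bf 31} (2003), 193--198.

\noindent[DMPT] D. Dong, N. Mani, H. T. Pham and J. Tidor, On monochromatic
solutions to linear equations over the integers, arXiv:2410.13758.

\noindent[GKW] T. Greenwood, J. Kariv and N. Williams, From discrete to
continuous: monochromatic 3-term arithmetic progressions, {\it Math. Comp.}
{\bf 93} (2024), 2959--2983.

\noindent[PRS] P. A. Parrilo, A. Robertson and D. Saracino, On the asymptotic
minimum number of monochromatic 3-term arithmetic progressions,
{\it J. Combin. Theory Ser. A} {\bf 115} (2008), 185--192.

\noindent[RZ] A. Robertson and D. Zeilberger, A 2-coloring of $[1,N]$ can have
$(1/22)N^2+O(N)$ monochromatic Schur triples, but not less!,
{\it Electron. J. Combin.} {\bf 5} (1998), R19.

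\noindent[S] T. Schoen, The number of monochromatic Schur triples,
{\it European J. Combin.} {\bf 20} (1999), 855--866.

\noindent[YM] G. Yang and Y. Mao, Complete resolution of the
Butler--Costello--Graham conjecture on monochromatic constellations,
arXiv:2604.02115.
\par}

\section*{\normalsize Appendix}

Here are the data for Lemma \ref{psd}. For an even or odd vector $x$, use the
coordinates
$$z_j=\sum_{i\le j}h_ix_i\quad(1\le j\le11),\qquad
z_j=h_jx_j\quad(12\le j\le16),\qquad z_{17}=7x_{17}.$$
Let $m=\bar F(L)$. In the even case $m=2(z_{11}+\dots+z_{17})$, and in the odd
case $m=z_{17}=0$. If $Z_j$ denotes the mean of $\bar F$ on $2I_j$, then
$$2Q(\bar f)=4\sum_{j=1}^{16}h_jx_jZ_j+4z_{17}\left(m-\tfrac12z_1\right)+\tfrac12m^2 .$$
For $12\le j\le16$ let $Y_j$ be the mean of $\bar F$ on $L-2I_j$. Then
$Z_j=m-Y_j$ in the even case and $Z_j=Y_j$ in the odd case. Integrating the
piecewise linear function $\bar F$ gives
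\begin{gather*}
Z_1=\tfrac{11z_1+7z_2+3z_3}{28},\quad Z_2=\tfrac{3z_3+8z_4+5z_5}{16},\quad
Z_3=\tfrac{z_5+z_6}2,\quad Z_4=\tfrac{z_6+z_7}2,\quad Z_5=\tfrac{z_7+2z_8+z_9}4,\\
Z_6=Y_{14}=\tfrac{z_9+z_{10}}2,\quad Z_7=\tfrac{3z_{10}+2z_{11}}5,\quad
Z_8=\tfrac{3z_{10}+97z_{11}}{100}+\tfrac{49}{320}z_{12},\\
Z_9=z_{11}+\tfrac{239}{320}z_{12}+\tfrac1{440}z_{13},\quad
Z_{10}=z_{11}+z_{12}+\tfrac{205}{352}z_{13}+\tfrac1{32}z_{14},\\
Z_{11}=z_{11}+z_{12}+z_{13}+\tfrac{39}{40}z_{14}+\tfrac{43}{60}z_{15}+
\begin{cases}\frac{31}{75}z_{16}+\frac13z_{17}&\text{(even)},\\
\frac{121}{300}z_{16}&\text{(odd)},\end{cases}\\
Y_{12}=z_{11}+z_{12}+\tfrac{1327}{1408}z_{13}+\tfrac58z_{14}+\tfrac{23}{64}z_{15}+\tfrac3{40}z_{16},\\
Y_{13}=\tfrac{15z_{10}+73z_{11}}{88}+\tfrac{21}{44}z_{12}+\tfrac{169}{1936}z_{13},\\
Y_{15}=\tfrac{6z_5+12z_6+11z_7+10z_8+5z_9}{44},\quad
Y_{16}=\tfrac{4z_1+7z_2+6z_3+8z_4+5z_5}{30}.
\end{gather*}

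These formulas determine symmetric rational matrices $N_\pm$, with
$H_+=z^TN_+z$, and with $H_-=z^TN_-z$ when $z_{13}=0$. The indices of $N_+$ are
$1,\dots,17$, and those of $N_-$ are $1,\dots,12,14,15,16$. We list the entries
on and above the diagonal. Those of $N_\pm$ are rounded to five places. Those of
$U_\pm$ are exact terminating decimals. They were obtained by Gaussian
elimination on $N_\pm-\frac1{100}I$, rounding each entry to three places before
using it. No software was used, and each instance of (\ref{ldl}) can be checked
by summing at most $17$ terms.

In rows $1$ to $10$ and columns $1$ to $12$ the even and odd cases agree. Row $i$
below starts in column $i$, and the omitted entries in columns up to $12$ are
zero.

{\scriptsize
\setlength{\arraycolsep}{2.5pt}
$$
\begin{array}{r|rrrrrr|rrrrrr}
i&\multicolumn{6}{c|}{N_\pm}&\multicolumn{6}{c}{U_\pm}\\ \hline
1&7.83036&-2.6875&-.16071&-1&-.625& &7.820&-2.688&-.161&-1&-.625&\\
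2&5.52841&-1.625&1&-.375&-1& &4.594&-1.680&.656&-.590&-1&\\
3&2&0&1&0&-1& &1.372&.219&.771&-.366&-1&\\
4&2&-2&1&.5&-1&-.5&1.733&-2.119&1.201&.660&-1&-.5\\
5&5.16667&-3.16667&.5&1&-.5&-1&2.007&-1.621&1.869&-.223&-1.111&-1\\
6&5.66667&-2.5&0&1&-.2&-.8&3.200&-1.715&.513&.449&-1.008&-.8\\
7&7.12&-4.62&0&1.14&-1.14&-.30625&3.470&-3.757&1.466&1.531&-1.569&-.306\\
8&9.4&-4.78&.06&-.06&-1.1875& &4.638&-3.677&1.768&-1.631&-1.519&\\
9&6.78&-2&0&-.50625& & &2.413&-1.657&-.518&-1.581& &\\
10&5.04778&-3.04778&0& & & &1.735&-2.341&-.372& & &
\end{array}
$$
}

\noindent
The entries in positions $(11,11)$, $(11,12)$ and $(12,12)$ are as follows.

{\scriptsize
$$
\begin{array}{c|rrrr}
 &N_+&U_+&N_-&U_-\\ \hline
(11,11)&9.04778&4.285&7.04778&2.285\\
(11,12)&6&4.486&4&2.486\\
(12,12)&9&2.653&7&2.645
\end{array}
$$
}

\noindent
The remaining columns in the even case are as follows.

{\scriptsize
\setlength{\arraycolsep}{3pt}
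$$
\begin{array}{r|rrrrr|rrrrr}
 &\multicolumn{5}{c|}{N_+}&\multicolumn{5}{c}{U_+}\\
i&13&14&15&16&17&13&14&15&16&17\\ \hline
1&0&0&0&-.26667&-1&0&0&0&-.267&-1\\
2&0&0&0&-.3&0&0&0&0&-.392&-.344\\
3&0&-.5&0&-.62222&0&0&-.5&0&-.771&-.146\\
4&0&.5&0&-.31111&0&0&.580&0&-.166&-.055\\
5&0&0&-.27273&-.33333&0&0&.990&-.273&-.175&-.109\\
6&0&0&-.54545&0&0&0&.264&-.766&-.317&-.164\\
7&0&0&-.5&0&0&0&-1.366&-.656&-.506&-.072\\
8&-.00455&0&-.45455&0&0&-.005&-1.077&-1.072&-.612&-.096\\
9&-1.16023&-1.0625&-.22727&0&0&-1.164&-.661&-.844&-.372&-.099\\
10&-1.17614&-2.8875&-1.43333&-.82667&-.66667&-1.974&-1.752&-1.692&-.813&-.772\\
11&6.34091&7.95&7.43333&6.82667&6.66667&3.426&4.514&4.104&5.127&5.496\\
12&7.16051&8.75&8.15625&9.85&10&2.386&2.742&2.535&3.819&3.978\\
13&12.71334&9.84694&10&10&10&5.011&1.458&2.105&1.361&1.102\\
14& &16.68474&10&10&10& &5.037&.195&-1.121&-1.047\\
15& & &11.91322&10&10& & &2.121&-.348&-.365\\
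16& & & &14.89778&12.13333& & & &1.448&-1.338\\
17& & & & &16& & & & &.681
\end{array}
$$
}

\noindent
The remaining columns in the odd case are as follows.

{\scriptsize
$$
\begin{array}{r|rrr|rrr}
 &\multicolumn{3}{c|}{N_-}&\multicolumn{3}{c}{U_-}\\
i&14&15&16&14&15&16\\ \hline
1&0&0&.26667&0&0&.267\\
2&0&0&.3&0&0&.392\\
3&0&0&.4&0&0&.549\\
4&0&0&.53333&0&0&.424\\
5&0&.27273&.33333&0&.273&.615\\
6&0&.54545&0&0&.766&.435\\
7&0&.5&0&0&.656&-.101\\
8&0&.45455&0&0&1.072&.134\\
9&.9375&.22727&0&.938&.844&.551\\
10&-.8875&-1.43333&-.80667&-.243&-1.175&.009\\
11&1.95&1.43333&.80667&1.823&.894&1.047\\
12&1.25&.71875&.15&-.171&.456&-.591\\
14&8.04188&0&0&6.168&-1.176&-1.086\\
15& &5.18595&.30303& &2.840&-.598\\
16& & &2.01778& & &.333
\end{array}
$$
}

\end{document}
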